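\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\kbar}{\overline{K}}
\newcommand{\gk}{G_K}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oh}{\widehat{\mathcal{O}}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\bdr}{B_{\mathrm{dR}}^+}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\GG}{\mathbf{G}}
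\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Gh}{\widehat{\Gamma}}
\newcommand{\Ut}{\widetilde{U}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Gp}{$(\mathrm{G}_p)$}

\begin{document}

\title[Second cohomology of good K\"ahler groups]{A note on the second cohomology of good K\"ahler groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carlson and Toledo conjectured that an infinite K\"ahler group has a subgroup of finite index with positive second Betti number. We prove this, without passing to a subgroup, for the linear K\"ahler groups which are good in the sense of Serre. Goodness in degree two at a single prime is enough. The proof rests on a formula, valid in every degree, for the odd characteristic classes of a Hodge-Tate local system, and on Borel's calculation of the stable cohomology of $GL_n(\Z)$.
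\end{abstract}

\maketitle

\section*{Introduction}
Let $X$ be a connected smooth projective variety over $\CC$, let $\Gamma=\pi_1(X(\CC))$ and let $\Gh$ be its profinite completion. Put $b_q(\Gamma)=\dim\HH^q(\Gamma,\Q)$. We regard $\HH^2(\Gamma,\Q)$ as the subspace of $\HH^2(X,\Q)$ of the classes which vanish on $\pi_2(X)$.

Carlson and Toledo conjectured that if $\Gamma$ is infinite, then a subgroup of finite index has $b_2>0$, and likewise for the fundamental group of any compact K\"ahler manifold (see \cite{Kol}, \cite[Conjecture~1.2]{KKM}). By Simpson's hard Lefschetz theorem, $b_2(\Gamma)>0$ as soon as an irreducible complex representation of $\Gamma$ has non-zero $\HH^1$. Reznikov \cite{Rez} proved the same conclusion when $\Gamma$ does not have property (T). Thus, for linear groups, the difficulty lies in the case where all representations are rigid. These underlie variations of Hodge structure, and the Griffiths line bundle provides a non-zero class in $\HH^2(X,\Q)$. However, a period domain is in general not aspherical, so there is no evident reason for this class to vanish on $\pi_2(X)$. In the rigid case, Klingler, Koziarz and Maubon \cite{KKM} proved the conjecture under additional assumptions on the variation of Hodge structure. Klingler \cite{Kli} obtained that virtually $b_2+b_4>0$ for linear duality groups of dimension at least $6$.

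In this note we treat the rigid case by $p$-adic Hodge theory. We assume nothing on the variations of Hodge structure. Instead, we use the following condition at a prime $p$:
\begin{quote}
\Gp\quad For every subgroup $\Gamma'\subset\Gamma$ of finite index, each class in $\HH^2(\Gamma',\Z/p)$ vanishes on a subgroup of finite index of $\Gamma'$.
\end{quote}
A group which is good in the sense of Serre \cite[I.2.6]{Ser} satisfies \Gp\ for every $p$. For a residually finite group, \Gp\ means that the central extensions by $\Z/p$ of its subgroups of finite index are residually finite.

\begin{thm}[Main Theorem]\label{thm:Main}
Assume that $\Gamma$ has a finite dimensional complex representation with infinite image and satisfies \Gp\ for one prime $p$. Then $b_2(\Gamma)>0$. In particular, the Carlson-Toledo conjecture holds for every good K\"ahler group which is linear over $\CC$.
\end{thm}

For variations of Hodge structure coming from geometry, we show that the Griffiths class itself comes from the group. Let $f:Y\to X$ be a smooth projective morphism and put $\lambda^k(f)=\sum_a a\,c_1(R^{k-a}f_*\Omega^a_{Y/X})$.

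\begin{thm}\label{thm:Gri}
If $\Gamma$ satisfies \Gp\ for one prime $p$, then $\lambda^k(f)$ vanishes on $\pi_2(X)$. Consequently, if the period map of $R^kf_*\Q$ has generic rank $r$, then $b_{2j}(\Gamma)>0$ for $0\le j\le r$.
\end{thm}

We do not prove the conjecture for groups which fail \Gp\ at every prime, and we do not claim that it holds for them. Without any goodness assumption, our argument gives the following profinite statement.

\begin{thm}\label{thm:Pro}
If $\Gamma$ has a finite dimensional complex representation with infinite image, then $\HH^2(\Gh,\qp)\oplus\HH^3(\Gh,\qp)\neq0$ for all but finitely many $p$.
\end{thm}

By Lazard's theorem, the Lie algebra cohomology of $\mathfrak{gl}_n$ gives classes $\ell_i(\LL)$ of degree $2i-1$ for every $\zp$-local system $\LL$. Pan and Petrov \cite{PP} studied these classes and found that, over a $p$-adic field, they are related to the Chern classes of the Hodge-Tate graded pieces of $\LL$. They announced a formula for the class of top degree, $i=\dim X+1$, on a proper variety. We prove a formula for every $i$ (Theorem~\ref{thm:for}), by a direct argument of Chern-Simons type. We apply it with $i=2$ on a variety of arbitrary dimension. This case does not reduce to curves, which do not detect transcendental classes. The formula shows that the Griffiths class comes from $\Gh$ whenever $\ell_2$ vanishes on $\Gh$. For an integral representation $\ell_2$ vanishes on $\Gamma$ by Borel's theorem, and \Gp\ allows us to pass from $\Gamma$ to $\Gh$.

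The first two sections contain preliminaries. The formula is proved in $\S\ref{sec:Con}$ and $\S\ref{sec:Cal}$. In $\S\ref{sec:Gri}$ and $\S\ref{sec:Rig}$ we study the Griffiths class, and in $\S\ref{sec:Pro}$ we deduce the three theorems.

\section*{Notation and convention}
Let $K$ be a finite extension of $\qp$, $C$ the completion of $\kbar$, $\gk$ the absolute Galois group, $\chi$ the cyclotomic character and $t\in\bdr$ the period of a generator of $\zp(1)$. Cohomology of a profinite group is continuous cohomology, unless we state otherwise. Representations are finite dimensional.

Rigid spaces are separated and are regarded as adic spaces. We regard $\oh^+$, $\oh$ and $\BB_i=\BB_{\dR}^+/\Fil^i$ as sheaves on the v-site. On a smooth rigid space, the cohomology of $\BB_i$ and of vector bundles over $\oh$ agrees with the pro-\'etale cohomology of \cite{Sch}. We write $D$ for the open unit disc.

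For a smooth space $Z$, let $F^i=\Omega^{\ge i}\subset\Omega^{\bullet}$ and $\Omega^{<i}=\Omega^{\bullet}/F^i$. We have the exact sequence
\begin{equation}\label{eq:les}
\HH^{q}_{\dR}(Z)\to\HH^q(Z,\Omega^{<i})\stackrel{\partial}{\to}\HH^{q+1}(Z,F^i)\to\HH^{q+1}_{\dR}(Z).
\end{equation}
The product $\Omega^{<1}\otimes F^{i-1}\to\Omega^{<i}$ satisfies $\partial(y\cup w)=\partial y\cup w$.

The cohomology of a groupoid $\cG=(\pr_0,\pr_1:\cG_1\rightrightarrows\cG_0)$ is that of its nerve $\cG_{\bullet}$. A group $G$, regarded as a groupoid, is denoted by $BG$. Two homomorphisms $g,g':\cG_1\to G$ are conjugate if $g'=\pr_0^*k\cdot g\cdot\pr_1^*k^{-1}$ for some $k:\cG_0\to G$. In this case they give homotopic maps of nerves, hence the same map on cohomology. If $v$ is a basis of a vector bundle or of a local system on a covering $U\to X$, its cocycle is the matrix $g$ on $U\times_XU$ with $\pr_1^*v=\pr_0^*v\cdot g$. Characteristic classes are pulled back along this cocycle.

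\section{Lemmas on group cohomology}\label{sec:Lem}
\begin{lem}[cf. {\cite[I.2.6]{Ser}}]\label{lem:eff}
Let $\Gamma$ be a finitely presented group satisfying \Gp. Then $\HH^3(\Gh,\zp)\to\HH^3(\Gamma,\zp)$ is injective.
\end{lem}
\begin{proof}
The limit of the Hochschild-Serre spectral sequences for the normal subgroups $\Gamma'$ of finite index is
\[
\HH^a(\Gh,\varinjlim\HH^b(\Gamma',\Z/p^m))\Rightarrow\HH^{a+b}(\Gamma,\Z/p^m).
\]
The row $b=1$ vanishes for any group. Hence $\HH^2(\Gh,\Z/p^m)$ embeds in the finite group $\HH^2(\Gamma,\Z/p^m)$, and therefore $\HH^3(\Gh,\zp)=\varprojlim\HH^3(\Gh,\Z/p^m)$. The row $b=2$ vanishes by \Gp\ and induction on $m$. So $\HH^3(\Gh,\Z/p^m)\to\HH^3(\Gamma,\Z/p^m)$ is injective for every $m$.
\end{proof}

\begin{thm}[{\cite[V.2.4.10]{Laz}, \cite{Bor}}]\label{thm:LB}
${ }$
\begin{enumerate}
\item For an open subgroup $G$ of $GL_n(\zp)$, there is a natural isomorphism $\HH^*(G,\qp)\cong\HH^*(\mathfrak{gl}_n,\qp)$.
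\item For $N$ large enough, $\HH^3(GL_N(\Z),\Q)=0$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:van}
Let $\Gamma$ be a finitely presented group satisfying \Gp\ and let $\Gamma\to GL_n(\Z)$ be a homomorphism. Then the induced map $\HH^3(GL_n(\zp),\qp)\to\HH^3(\Gh,\qp)$ is zero.
\end{lem}
\begin{proof}
The space $\HH^3(\mathfrak{gl}_n,\qp)$ is spanned by the class of $\mathrm{tr}(x[y,z])$, which extends to $\mathfrak{gl}_N$ for $N\ge n$. By Theorem~\ref{thm:LB}(i), we may therefore assume that $n$ is large. The homology groups of $GL_n(\Z)$ are finitely generated, so $\HH^3(GL_n(\Z),\zp)$ is finite by Theorem~\ref{thm:LB}(ii). Hence every class in $\HH^3(GL_n(\zp),\zp)$ becomes torsion on $\Gamma$. It is then torsion on $\Gh$ by Lemma~\ref{lem:eff}.
\end{proof}

The next lemma is well known.
\begin{lem}\label{lem:HL}
Let $\Gamma$ be as in the Introduction and let $V$ be an irreducible complex representation with $\HH^1(\Gamma,V)\ne0$. Then the cup product $\HH^1(\Gamma,V)\times\HH^1(\Gamma,V^{\vee})\to\HH^2(\Gamma,\CC)$ is non-zero.
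\end{lem}
\begin{proof}
Let $\omega$ be an ample class and $0\ne\alpha\in\HH^1(\Gamma,V)=\HH^1(X,V)$. By the hard Lefschetz theorem for semisimple local systems \cite[Lemma~2.6]{Sim} and Poincar\'e duality, there is $\beta\in\HH^1(X,V^{\vee})=\HH^1(\Gamma,V^{\vee})$ such that $\alpha\cup\beta\cup\omega^{\dim X-1}\ne0$.
\end{proof}

\section{Period sheaves and Galois cohomology}\label{sec:Per}
We need the Poincar\'e lemma of \cite[\S6]{Sch} in a form which is visibly functorial.

\begin{construction}\label{con:kappa}
Let $Z$ be a smooth rigid space over $K$ and let $i\ge1$. Let $T=\mathrm{Spa}(R,R^+)$ be an affinoid perfectoid space with a map to an open affinoid $\mathrm{Spa}(A)\subset Z$ having \'etale coordinates $z_1,\dotsc,z_d$. Put $J=\ker(A\widehat{\otimes}_K\BB_i(R)\to R)$ and let $\DR_i(T)$ be the complex with terms
\[
\DR_i^k(T)=\bigl((A\widehat{\otimes}_K\BB_i(R))/J^{i-k}\bigr)\otimes_A\Omega_A^k,\qquad0\le k<i.
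\]
It is filtered by the subcomplexes $\Fil^a$ with terms $(J^{a-k}/J^{i-k})\otimes\Omega^k_A$, where $J^m$ is the unit ideal for $m\le0$. Let $\xi$ generate the kernel of $\BB_i(R)\to R$, lift the image of $z_a$ to $\tilde z_a\in\BB_i(R)$ and put $X_a=z_a-\tilde z_a$. Since the coordinates are \'etale, for $m\le i$ we have
\[
(A\widehat{\otimes}_K\BB_i(R))/J^m=\BB_i(R)[X_1,\dotsc,X_d]/(\xi,X_1,\dotsc,X_d)^m.
\]
Thus $\DR_i$ does not depend on $A$, it is a complex of v-sheaves on $Z$, and $\BB_i\to\DR_i$ is a filtered quasi-isomorphism. The maps $\Omega_Z^{<i}\to\DR_i\leftarrow\BB_i$ are maps of filtered differential graded algebras, strictly functorial in $Z$. They define
\[
\kappa:\HH^q(Z,\Omega^{<i})\to\HH^q(Z,\BB_i),\qquad\kappa:\HH^q(Z,F^a)\to\HH^q(Z,\Fil^a\BB_i),
\]
also when $Z$ is simplicial. These maps commute with pull-backs, products and connecting homomorphisms.
\end{construction}

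Part (i) of the following theorem is the geometric form of the calculations of Tate \cite{Tate} and Hyodo \cite{Hyo}.

\begin{thm}[\cite{Sch}]\label{thm:Sch}
Let $X$ be a quasi-compact smooth rigid space over $K$.
\begin{enumerate}
\item The following map is bijective:
\[
\HH^q(X,\Omega^{<i})\oplus\HH^{q-1}(X,\Omega^{<i})\to\HH^q(X,\BB_i);\quad(\alpha,\beta)\mapsto\kappa(\alpha)+\log\chi\cup\kappa(\beta).
\]
\item If $X$ is proper, then $V=\HH^q(X_C,\qp)$ is de Rham, $\HH^q(X_C,\BB_i)=V\otimes\bdr/t^i$, and the map $\HH^q(X,\Omega^{<i})\to\HH^q(X_C,\BB_i)$ induced by $\kappa$ is injective.
\item For a $\zp$-local system $\LL$ on a smooth proper rigid space $Y$ over $C$, we have $\HH^0(Y,\LL\otimes\oh)=\HH^0(Y,\LL)\otimes C$.
\end{enumerate}
\end{thm}
\begin{proof}
(i) The sheaf $\gr^a\BB_i=\oh(a)$, $a<i$, is resolved by the complex with terms $\gr^{a-k}\OO\BB_{\dR}\otimes\Omega^k$. By \cite[Proposition~6.16(ii)]{Sch}, the derived direct image of $\gr^j\OO\BB_{\dR}$ to $X_{\text{\'et}}$ vanishes for $j\neq0$ and is $\OO\oplus\OO\log\chi[-1]$ for $j=0$. Hence the derived direct image of $\oh(a)$ is $\Omega^a[-a]\oplus\Omega^a\log\chi[-a-1]$. This proves the assertion on the graded pieces, which suffices.

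(ii), (iii) These follow from the primitive and the de Rham comparison theorems \cite[Theorems~5.1, 8.4]{Sch}. For the injectivity, note that $\HH^q(X,\Omega^{<i})=\HH^q_{\dR}(X)/\Fil^i$, and that $\kappa$ is the reduction of the comparison map, which identifies $\Fil^a\HH^q_{\dR}(X)$ with $(V\otimes t^a\bdr)^{\gk}$.
\end{proof}

\begin{dfn}
We denote by $N:\HH^q(X,\BB_i)\to\HH^{q-1}(X,\Omega^{<i})$ the second projection in Theorem~\ref{thm:Sch}{\rm(i)}. It commutes with pull-backs.
\end{dfn}

\begin{lem}\label{lem:c1}
For a line bundle $E$ on $X$, the class $\kappa(c_1(E))\in\HH^2(X,\BB_2)$ is, up to sign, the image of the \'etale Chern class of $E$ under $\qp(1)=\qp t\subset\BB_2$.
\end{lem}
\begin{proof}
Let $\mathcal{U}$ be the v-sheaf of pairs $(u,u^{\flat})$, where $u$ is a section of the inverse image of $\OO_X^{\times}$ and $u^{\flat}$ is a compatible system of $p$-power roots of $u$ in $\oh$. It is an extension of $\OO_X^{\times}$ by $\zp(1)$, and its connecting homomorphism is the \'etale Chern class. The maps $(u,u^{\flat})\mapsto\log(u/[u^{\flat}])$ and $u\mapsto\mathrm{d}\log u$ form a morphism of complexes $[\mathcal{U}\to\OO_X^{\times}]\to\DR_2$. It sends the generator of $\zp(1)$ to $-t$.
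\end{proof}

\begin{lem}\label{lem:Tate}
Let $W$ be a de Rham representation of $\gk$ and let $v,z\in W\otimes\bdr/t^2$. If $v$ is invariant and $(\sigma-1)z=\log\chi(\sigma)\,v$ for all $\sigma\in\gk$, then $v=0$.
\end{lem}
\begin{proof}
Since $W$ is de Rham, the $\gk$-module $W\otimes\bdr/t^2$ is a direct sum of modules $t^m\bdr/t^{m+2}\bdr$. We treat each summand separately. By \cite{Tate}, $C(j)^{\gk}=0$ for $j\ne0$, $C^{\gk}=K$, and $\log\chi$ is not a coboundary in $C$. So the summand has no invariants unless $m=0$ or $m=-1$, and then $v\in K$. If $m=0$, we conclude by reducing modulo $t$. If $m=-1$, the image of $z$ in $C(-1)$ is invariant, so $z\in C$, and again $v=0$.
\end{proof}

\begin{dfn}\label{dfn:HT}
A Hodge-Tate filtration of a $\zp$-local system $\LL$ on $X$ is a finite decreasing filtration of $\LL\otimes\oh$ by subbundles, with isomorphisms $\gr^m\cong E_m\otimes\oh(m)$ for vector bundles $E_m$ on $X$. Its Griffiths class is $\lambda(\LL)=\sum_m m\,c_1(E_m)$.
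\end{dfn}

A de Rham local system has a functorial Hodge-Tate filtration, with $E_m=\gr^{-m}D_{\dR}(\LL)$ (\cite[Proposition~7.9]{Sch}, \cite[\S2.2]{CS}). Here $D_{\dR}(\LL)$ is a filtered vector bundle with an integrable connection. On de Rham local systems, $D_{\dR}$ commutes with tensor products and duals (\cite[\S7]{Sch}, \cite{LZ}).

\section{Construction of the characteristic classes}\label{sec:Con}
For a linear algebraic group $G$ over $\Q$, we have $\HH^q(BG,\Omega^a)=\HH^{q-a}(G,\mathrm{Sym}^a\mathfrak{g}^{\vee})$ (see \cite{Tot}; the formula goes back to Bott). This vanishes for $q<a$, and hence $\HH^{2i}(BG,F^i)=(\mathrm{Sym}^i\mathfrak{g}^{\vee})^G$. Let $c_1\in\HH^2(BGL_1,F^1)$ be the class of $\mathrm{d}\log$. Let $\ch_i\in\HH^{2i}(BGL_n,F^i)$ be the class whose restriction to the diagonal torus is the sum of the $c_1^i/i!$ over the $n$ factors.

Let $P\subset GL_n$ be the upper triangular subgroup. An invariant polynomial on $\mathrm{Lie}(P)$ is determined by its restriction to the diagonal matrices. Hence, for a homomorphism $\beta=(\beta_{jk})$ from a groupoid in smooth rigid spaces to $P$, we have
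\begin{equation}\label{eq:whitney}
\beta^*\ch_i=\frac1{i!}\sum_{j=1}^n(\beta_{jj}^*c_1)^i.
\end{equation}

\begin{lem}\label{lem:disc}
For a smooth affinoid $Z$, the map $\HH^*_{\dR}(Z)\to\HH^*_{\dR}(Z\times D^k)$ is bijective.
\end{lem}
\begin{proof}
The space $Z\times D^k$ is quasi-Stein, so global forms compute its de Rham cohomology. Termwise integration of power series preserves convergence on $Z\times D^k$ and gives the usual homotopy.
\end{proof}

\begin{construction}\label{con:ell}
Let $\GG_n=1+M_n(D)$, an open subgroup of the rigid group $GL_n$ over $\qp$, and let $G_n=\GG_n(\qp)=1+pM_n(\zp)$. Let $i\geq1$. By Lemma~\ref{lem:disc}, $\HH^q_{\dR}(B\GG_n)=0$ for $q>0$. By \eqref{eq:les}, there is a unique class
\[
\cs_i\in\HH^{2i-1}(B\GG_n,\Omega^{<i})\quad\text{with}\quad\partial\,\cs_i=\ch_i.
\]
We fix the sign of $\partial$ so that, for $n=1$, $\cs_1$ is the class of the homomorphism $\log$.

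Since the $\GG_n^k$ are Stein, $\cs_i$ is represented by a cocycle of global forms. Its component in $\Omega^0$ is an analytic group cocycle on $\GG_n^{2i-1}$. Restricting it to $G_n$ and using Theorem~\ref{thm:LB}(i), we obtain
\[
\ell_i\in\HH^{2i-1}(G_n,\qp)=\HH^{2i-1}(GL_n(\zp),\qp).
\]
For a $\zp$-local system $\LL$ of rank $n$ on $X$, let $\ell_i(\LL)\in\HH^{2i-1}(X,\qp)$ be the pull-back of $\ell_i$. We use the same symbol for its image in $\HH^{2i-1}(X,\BB_i)$.
\end{construction}

\begin{rem}
This is the transgression which underlies Karoubi's relative Chern character and the $p$-adic Borel regulator. Up to normalization, $\ell_i$ is the primitive class of degree $2i-1$ of $\mathfrak{gl}_n$ (cf. \cite{HK}, \cite{Tam}). Our proofs do not use this identification.
\end{rem}

From now on we regard $\GG_n$ over $K$, and $G_n$ as a constant profinite v-sheaf over $K$.

\begin{lem}\label{lem:res}
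The restriction of $\kappa(\cs_i)$ to $\HH^{2i-1}(BG_n,\BB_i)$ is the image of $\ell_i$.
\end{lem}
\begin{proof}
In Construction~\ref{con:kappa}, let $Z=\GG_n^k$ and suppose that $T\to Z$ factors through $G_n^k$. An element of $A$ then defines a continuous $K$-valued function on $T$, hence an element of $\BB_i(R)$. This canonical lift of $A\to R$ gives a $\BB_i(R)$-linear map $\DR_i^0(T)\to\BB_i(R)$. Extended by zero in positive degrees, it is a morphism of complexes $\DR_i\to\BB_i$ on the nerve of $BG_n$, left inverse to $\BB_i\to\DR_i$. Its composite with $\Omega^{<i}\to\DR_i$ takes the component in $\Omega^0$ and restricts it to $G_n^k$.
\end{proof}

\section{Calculation of the characteristic classes}\label{sec:Cal}
This section is devoted to the following formula. For $X$ proper and $i=\dim X+1$, it is the formula of Pan and Petrov \cite{PP}, up to normalization.

\begin{thm}\label{thm:for}
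Let $X$ be a quasi-compact smooth rigid space over $K$ and let $\LL$ be a $\zp$-local system on $X$ with a Hodge-Tate filtration. For every $i\ge1$, we have
\[
N(\ell_i(\LL))=\sum_m m\,\ch_{i-1}(E_m)\quad\text{in }\HH^{2i-2}(X,\Omega^{<i}).
\]
\end{thm}

Both sides commute with pull-backs. The pull-back on $\HH^*(-,\Omega^{<i})$ is injective for a finite \'etale covering, by the trace, and for a flag bundle, by the projective bundle formula. So we may and do assume that $\LL$ has constant rank $n$, that $\LL/p$ and $\mu_p$ are trivialized on $X$, and that $\LL\otimes\oh$ has a complete flag with successive quotients $\cE_j\otimes\oh(a_j)$, $1\le j\le n$, where the $\cE_j$ are line bundles on $X$. The right hand side of the formula is then $\sum_ja_jc_1(\cE_j)^{i-1}/(i-1)!$.

\begin{lem}\label{lem:cover}
There exist an affinoid \'etale covering $U\to X$, an affinoid perfectoid pro-\'etale covering $\Ut\to U$, and the following data:
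\begin{enumerate}
\item bases $f$ of $\LL$ and $\varepsilon$ of $\zp(1)$ on $\Ut$ lifting the given trivializations, and bases $e_j$ of $\cE_j$ on $U$;
\item a matrix $h\in GL_n(\oh^+(\Ut))$ such that the basis $fh$ is adapted to the flag and its $j$-th vector maps to $e_j\otimes\varepsilon^{a_j}$ in the $j$-th quotient;
\item a matrix $h_0\in GL_n(\OO^+(U))$ with $h_0\equiv h\bmod p$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose an affinoid perfectoid covering $\Ut=\varprojlim U_{\alpha}$ of $X$, with surjective transition maps, on which $f$ and $\varepsilon$ exist and such that the $e_j$ exist on some $U_{\alpha}$. In the basis $f$, the flag is a map from $\Ut$ to the flag variety. The latter is covered by the generic fibres of the $p$-adic completions of its standard affine charts, and over each chart there is a section to $GL_n$ defined over $\Z$. After refining $\Ut$, we therefore find $h\in GL_n(\oh^+(\Ut))$ such that $fh$ is adapted to the flag.

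The $j$-th vector of $fh$ maps to $\varphi_je_j\otimes\varepsilon^{a_j}$ with $\varphi_j\in\oh(\Ut)^{\times}$. As $\varinjlim\OO(U_{\alpha})$ is dense in $\oh(\Ut)$, there is $\varphi_j'\in\OO(U_{\alpha})$, for some $\alpha$, with $\varphi'_j/\varphi_j\equiv1\bmod p$. It is a unit, since $\Ut\to U_{\alpha}$ is surjective. Replacing $e_j$ by $\varphi'_je_j$, we get $\varphi_j\in\oh^+(\Ut)^{\times}$. Dividing the $j$-th column of $h$ by $\varphi_j$, we get (ii). Finally, $\oh^+(\Ut)$ is the $p$-adic completion of $\varinjlim\OO^+(U_{\alpha})$. So $h_0$ exists on $U=U_{\alpha}$ for $\alpha$ large.
\end{proof}

Let $U_{\bullet}$ and $\Ut_{\bullet}$ be the \v{C}ech nerves of $U\to X$ and $\Ut\to X$. Let
\[
\gamma:\Ut_1\to G_n,\qquad\chi:\Ut_1\to1+p\zp,\qquad u_j\in\OO(U_1)^{\times}
\]
be the cocycles of $f$, $\varepsilon$ and $e_j$. The cocycle of $fh$ is $b=\pr_0^*h^{-1}\cdot\gamma\cdot\pr_1^*h$. By Lemma~\ref{lem:cover}(ii), it is upper triangular and
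\begin{equation}\label{eq:diag}
b_{jj}=u_j\chi^{a_j}.
\end{equation}
Put $w=\pr_0^*h_0^{-1}\cdot\pr_1^*h_0\in GL_n(\OO^+(U_1))$. We have $b\equiv w\bmod p$. Since $\Ut_1\to U_1$ is surjective, it follows that on $U_1$
\begin{equation}\label{eq:w}
w_{jk}\equiv0\quad(j>k),\qquad w_{jj}\equiv u_j\pmod p.
\end{equation}
In particular, $w_{jj}$ and $u_j$ are units of $\OO^+(U_1)$.

The flag is not defined on the \'etale site of $X$, but its reduction modulo $p$ is. The next construction parametrizes the triangular cocycles which are close to this reduction.

\begin{construction}\label{con:gpd}
Put $\cG_0=U$ and
\[
\cG_1=\{(x_0,x_1,\beta)\in U_1\times P\mid h_0(x_0)\,\beta\,h_0(x_1)^{-1}\in\GG_n\}.
\]
This is an open subspace of $U_1\times P$. With the composition $(x_0,x_1,\beta)(x_1,x_2,\beta')=(x_0,x_2,\beta\beta')$, we obtain a groupoid $\cG$ in smooth rigid spaces, with a projection $\pi:\cG_{\bullet}\to U_{\bullet}$. As $h_0$ and $h_0^{-1}$ are integral, the condition defining $\cG_1$ is equivalent to
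\begin{equation}\label{eq:cond}
\beta-w(x_0,x_1)\in M_n(D).
\end{equation}
We have homomorphisms
\[
\beta:\cG_1\to P,\qquad g=\pr_0^*h_0\cdot\beta\cdot\pr_1^*h_0^{-1}:\cG_1\to\GG_n,\qquad\tau_j=\beta_{jj}/u_j:\cG_1\to\GG_1.
\]
That $\tau_j$ takes values in $\GG_1$ follows from \eqref{eq:w} and \eqref{eq:cond}. The cocycle $b$ satisfies \eqref{eq:cond}, so it defines a map of simplicial v-sheaves $s:\Ut_{\bullet}\to\cG_{\bullet}$. The composite $\pi\circ s$ is the natural map $\Ut_{\bullet}\to U_{\bullet}$.
\end{construction}

By descent, we identify the cohomology of $U_{\bullet}$ and of $\Ut_{\bullet}$ with that of $X$.

\begin{lem}\label{lem:gpd}
${ }$
\begin{enumerate}
\item The map $\pi^*:\HH^*_{\dR}(X)\to\HH^*_{\dR}(\cG)$ is bijective.
\item We have $s^*\kappa(g^*\cs_i)=\ell_i(\LL)$ in $\HH^{2i-1}(X,\BB_i)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) By \eqref{eq:w}, the condition \eqref{eq:cond} is automatic below the diagonal, and every upper triangular matrix satisfying it is invertible. So the functions $\beta_{jk}-w_{jk}$, $j\le k$, identify $\cG_1$ with $U_1\times D^{n(n+1)/2}$. Hence $\cG_q\cong U_q\times D^{qn(n+1)/2}$ over the affinoid $U_q$. By Lemma~\ref{lem:disc}, $\pi^*$ is an isomorphism in each simplicial degree.

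(ii) We have $g\circ s=\pr_0^*k\cdot\gamma\cdot\pr_1^*k^{-1}$ with $k=h_0h^{-1}$. As $k\equiv1\bmod p$, it is a map $\Ut\to\GG_n$. Thus $g\circ s$ and $\gamma$ are conjugate as homomorphisms to $\GG_n$, and the left hand side equals $\gamma^*\kappa(\cs_i)$. This is $\ell_i(\LL)$ by Lemma~\ref{lem:res}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:for}]
Put $z_j=c_1(\cE_j)\in\HH^2(X,F^1)$. Let $y_j\in\HH^1(\cG,\Omega^{<1})$ be the class of $\log\tau_j$ and let $x_j=\partial y_j=\tau_j^*c_1$. Since $\beta_{jj}=u_j\tau_j$, we have $\beta_{jj}^*c_1=\pi^*z_j+x_j$. The homomorphisms $g$ and $\beta$ are conjugate in $GL_n$. So \eqref{eq:whitney} gives, in $\HH^{2i}(\cG,F^i)$,
\[
\partial(g^*\cs_i)=\frac1{i!}\sum_j(\pi^*z_j+x_j)^i=\pi^*Q+\partial\Bigl(\sum_jy_j\cup v_j\Bigr),
\]
where
\[
Q=\frac1{i!}\sum_jz_j^i\in\HH^{2i}(X,F^i),\qquad v_j=\frac1{i!}\sum_{k=1}^i\binom ikx_j^{k-1}(\pi^*z_j)^{i-k}\in\HH^{2i-2}(\cG,F^{i-1}).
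\]
By \eqref{eq:les}, $\pi^*Q$ vanishes in $\HH^{2i}_{\dR}(\cG)$. By Lemma~\ref{lem:gpd}(i), $Q$ vanishes in $\HH^{2i}_{\dR}(X)$, so $Q=\partial\eta_0$ for some $\eta_0$. Now $g^*\cs_i-\pi^*\eta_0-\sum_jy_j\cup v_j$ is killed by $\partial$. Hence it comes from $\HH^{2i-1}_{\dR}(\cG)=\pi^*\HH^{2i-1}_{\dR}(X)$. We conclude that
\begin{equation}\label{eq:key}
g^*\cs_i=\pi^*\eta+\sum_jy_j\cup v_j\quad\text{for some }\eta\in\HH^{2i-1}(X,\Omega^{<i}).
\end{equation}

We apply $s^*\kappa$ to this equality. By \eqref{eq:diag}, $\tau_j\circ s=\chi^{a_j}$, so $s^*\kappa(y_j)=a_j\log\chi$ in $\HH^1(X,\oh)$. The class $s^*\kappa(x_j)\in\HH^2(X,\Fil^1\BB_i)$ is the boundary of this class for $0\to\Fil^1\BB_i\to\BB_i\to\oh\to0$. It vanishes, because $\log\chi$ has coefficients in $\qp\subset\BB_i$. Therefore only the term $k=1$ of $v_j$ survives, and Lemma~\ref{lem:gpd}(ii) turns \eqref{eq:key} into
\[
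\ell_i(\LL)=\kappa(\eta)+\log\chi\cup\kappa\Bigl(\sum_j\frac{a_jz_j^{i-1}}{(i-1)!}\Bigr).\qedhere
\]
\end{proof}

\section{The Griffiths class and the fundamental group}\label{sec:Gri}
In this section, $X$ is a geometrically connected smooth projective variety over $K$. Put $\Pi=\pi_1^{\text{\'et}}(X)$ and $\Delta=\pi_1^{\text{\'et}}(X_{\kbar})$. We do not distinguish $X$ from its analytification.

\begin{prop}\label{prop:asph}
Let $\LL$ be a $\zp$-local system on $X$ with a Hodge-Tate filtration. If the pull-back of $\ell_2$ to $\HH^3(\Delta,\qp)$ is zero, then the \'etale class $\lambda(\LL)$ lies in the image of
\[
\HH^2(\Delta,\qp(1))\to\HH^2(X_{\kbar},\qp(1)).
\]
\end{prop}
\begin{proof}
Put $V=\HH^2(X_{\kbar},\qp)$, let $A\subset V$ be the image of $\HH^2(\Delta,\qp)$ and put $W=V/A$. The subspace $A$ is stable under $\gk$, so $W$ is a de Rham representation.

By Theorem~\ref{thm:for}, we have $\ell_2(\LL)=\kappa(\eta)+\log\chi\cup\kappa(\lambda(\LL))$ in $\HH^3(X,\BB_2)$ for some $\eta$. The classes $\ell_2(\LL)$ and $\log\chi$ vanish on $X_C$. So $\eta=0$ by Theorem~\ref{thm:Sch}(ii), that is,
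\begin{equation}\label{eq:l2}
\ell_2(\LL)=\log\chi\cup\kappa(\lambda(\LL)).
\end{equation}

Let $\gk^{\delta}$ be $\gk$ as an abstract group. For a sheaf $\mathcal{F}$, consider the map $R\Gamma(X,\mathcal{F})\to R\Gamma(\gk^{\delta},R\Gamma(X_C,\mathcal{F}))$. The Hochschild-Serre spectral sequence of the target attaches to each $x\in\HH^3(X,\mathcal{F})$ vanishing on $X_C$ a class
\[
e(x)\in\HH^1(\gk^{\delta},\HH^2(X_C,\mathcal{F})).
\]
The same construction applies to $\Delta\subset\Pi$, using the complex of $\gk$-modules of $\Delta$-invariant continuous functions on $\Pi^{\bullet+1}$. It commutes with the passage from $\Pi$ to $X$ and with $\qp\to\BB_2$.

By assumption, $e$ is defined on the pull-back of $\ell_2$ to $\Pi$. Hence $e(\ell_2(\LL))\in\HH^1(\gk^{\delta},V\otimes\bdr/t^2)$ comes from $\HH^1(\gk^{\delta},\HH^2(\Delta,\qp))$, and it vanishes in $\HH^1(\gk^{\delta},W\otimes\bdr/t^2)$. On the other hand, by \eqref{eq:l2} and Lemma~\ref{lem:c1}, it is represented there by $\sigma\mapsto\pm\log\chi(\sigma)\,v$, where $v$ is the image of $\lambda(\LL)$ in $W(1)\subset W\otimes\bdr/t^2$. By Lemma~\ref{lem:Tate}, $v=0$.
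\end{proof}

\section{Rigid representations}\label{sec:Rig}
Let $X$ and $\Gamma$ be as in the Introduction and let $p$ be any prime. Fix a field isomorphism $\CC\cong\qpbar$. Then $X$ has a model $X_K$ over a finite extension $K$ of $\qp$, and $\Delta=\Gh$. We enlarge $K$ whenever it is convenient. Throughout this section, we make the following assumption.

\begin{ass}\label{ass}
$\Gamma$ has a complex representation with infinite image, and $\HH^1(\Gamma,V)=0$ for every irreducible complex representation $V$.
\end{ass}

\begin{prop}\label{prop:rigid}
There exist a representation $\Lambda$ of $\Gamma$ on a free $\Z$-module of finite rank and a de Rham $\zp$-local system $\LL$ on $X_K$ such that $\LL|_{\Gamma}=\Lambda\otimes\zp$ and $\lambda(\LL)\ne0$ in $\HH^2(X,\Q)$.
\end{prop}

A tensor product of semisimple representations is semisimple in characteristic $0$. So the assumption implies that there are no non-split extensions between irreducible representations. Hence all complex representations of $\Gamma$ are semisimple and have $\HH^1=0$. In particular, $b_1(X)=0$ and all characters of $\Gamma$ have finite order. Let $n$ be the dimension of an irreducible representation with infinite image, and let $\mathcal{R}$ be the set of isomorphism classes of irreducible representations of dimension $n$. It is finite, since its elements are isolated points of the character variety.

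\begin{construction}\label{con:order}
An irreducible local system on $X$ with finite determinant and $\HH^1(X,\mathrm{End}^0)=0$ is integral, by Esnault and Groechenig \cite[Theorem~1.1]{EG}. So we may take each $\rho\in\mathcal{R}$ with coefficients in the ring of integers of a number field. The image $\Lambda$ of $\Z[\Gamma]$ in $\prod_{\rho\in\mathcal{R}}M_n(\CC)$ is then a free $\Z$-module of finite rank. We let $\Gamma$ act on $\Lambda$ by conjugation. The map $\CC[\Gamma]\to\prod_{\rho}M_n(\CC)$ is surjective. Its kernel is stable under $\mathrm{Aut}(\CC)$, hence defined over $\Q$. Therefore
\[
\Lambda\otimes\CC=\prod_{\rho\in\mathcal{R}}M_n(\CC).
\]

By integrality, $\mathcal{R}$ is also the set of classes of continuous irreducible representations $\Delta\to GL_n(\qpbar)$. The ring $\Lambda\otimes\zp$ is the quotient of $\zp[[\Delta]]$ by the intersection of their kernels. This ideal is stable under conjugation by $\Pi$. So $\Pi$ acts continuously on $\Lambda\otimes\zp$, extending the action of $\Gamma$. Let $\LL$ be the corresponding local system on $X_K$.
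\end{construction}

\begin{lem}\label{lem:ext}
After enlarging $K$, there is a finite extension $F\subset K$ of $\qp$ such that each $\rho\in\mathcal{R}$ extends to a de Rham $F$-local system $\mathbb{V}_{\rho}$ on $X_K$, and $\LL\otimes F=\bigoplus_{\rho}\mathbb{V}_{\rho}\otimes_F\mathbb{V}_{\rho}^{\vee}$. In particular, $\LL$ is de Rham.
\end{lem}
\begin{proof}
Let $F$ contain the coefficients of all the $\rho$. We may assume that $X_K$ has a rational point, so that $\Pi=\Delta\rtimes\gk$, and that $\Pi$ fixes every element of $\mathcal{R}$. Then $\Pi$ acts on each factor $M_n(F)$ of $\Lambda\otimes F$ through a continuous homomorphism to $PGL_n(F)$, which on $\Delta$ is induced by $\rho$. The map $SL_n(F)\to PGL_n(F)$ is a local isomorphism. So, after enlarging $K$, the restriction to $\gk$ lifts to $SL_n(F)$. This lift and $\rho$ together define a representation of $\Pi$. It is irreducible on $\Delta$, so by Petrov's theorem \cite[Theorem~1]{Pet} it becomes de Rham after a twist by a character of $\gk$. Let $\mathbb{V}_{\rho}$ be this twist, and enlarge first $F$ and then $K$.
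\end{proof}

Put $M_{\rho}=\mathbb{V}_{\rho}\otimes_F\oh$ and $D_{\rho}=D_{\dR}(\mathbb{V}_{\rho})\otimes_{F\otimes K}K$. These are the direct summands of $\mathbb{V}_{\rho}\otimes_{\qp}\oh$ and $D_{\dR}(\mathbb{V}_{\rho})$ cut out by the same idempotent of $F\otimes_{\qp}K$. So $M_{\rho}$ has a filtration with graded pieces $E_{\rho,m}\otimes\oh(m)$, where $E_{\rho,m}=\gr^{-m}D_{\rho}$. All these vector bundles are algebraic by GAGA. Since $D_{\rho}$ has a connection, $\sum_mc_1(E_{\rho,m})=0$ in $\HH^2(X,\Q)$. From $D_{\dR}(\LL)=\bigoplus_{\rho}D_{\rho}\otimes D_{\rho}^{\vee}$, we then get
\begin{equation}\label{eq:sum}
\lambda(\LL)=\sum_{\rho}\sum_{a,b}(a-b)\,c_1(E_{\rho,a}\otimes E_{\rho,b}^{\vee})=2n\sum_{\rho}\sum_mm\,c_1(E_{\rho,m}).
\end{equation}

\begin{lem}\label{lem:const}
If $\lambda(\LL)=0$, then $M_{\rho}\cong D_{\rho}\otimes\oh$ on $X_C$ for every $\rho\in\mathcal{R}$.
\end{lem}
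\begin{proof}
We work on $X_C$ and trivialize the Tate twists. Choose $m_0$ with $\Fil^{m_0}M_{\rho}=M_{\rho}$ for all $\rho$. Then
\[
\bigotimes_{\rho}\bigotimes_{m>m_0}\det\Fil^mM_{\rho}\cong\mathcal{N}\otimes\oh,\qquad\mathcal{N}=\bigotimes_{\rho,m}(\det E_{\rho,m})^{m-m_0}.
\]
By \eqref{eq:sum}, $c_1(\mathcal{N})=0$ in $\HH^2(X,\Q)$. As $b_1(X)=0$, a power $\mathcal{N}^k$ with $k>0$ is trivial. Now $\mathcal{N}^k\otimes\oh$ is a line subbundle of $\mathbb{W}\otimes_F\oh$, where
\[
\mathbb{W}=\Bigl(\bigotimes_{\rho}\bigotimes_{m>m_0}\wedge^{r_{\rho,m}}\mathbb{V}_{\rho}\Bigr)^{\otimes k},\qquad r_{\rho,m}=\mathrm{rk}\,\Fil^mM_{\rho}.
\]
By Theorem~\ref{thm:Sch}(iii), its global generator is a vector of $\mathbb{W}^{\Delta}\otimes_FC$. On the universal pro-finite \'etale covering of $X_C$, the filtrations define a map to a product of flag varieties. We have shown that its composite with a Pl\"ucker-Segre-Veronese embedding is constant, with value a $\Delta$-fixed $C$-point. Hence the filtration of $M_{\rho}$ comes from a $\Delta$-stable filtration of $\rho\otimes C$. As $\rho$ is irreducible, it has only one non-zero graded piece.
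\end{proof}

The following counting argument is of the kind used in \cite{EG}.

\begin{lem}\label{lem:unit}
If $\lambda(\LL)=0$, then every $\rho\in\mathcal{R}$ is unitary.
\end{lem}
\begin{proof}
We regard $D_{\rho}$ as a vector bundle on $X=X_{\kbar}$. Let $Y\to X$ be a morphism from a connected smooth projective curve, and suppose that $D_{\rho}|_Y$ has a line subbundle of positive degree. A power of this subbundle has a non-zero section, which necessarily vanishes at some point. By Lemma~\ref{lem:const} and Theorem~\ref{thm:Sch}(iii), this section lies in
\[
\HH^0(Y_C,M_{\rho}^{\otimes k})=(\rho^{\otimes k})^{\pi_1(Y)}\otimes C.
\]
But a non-zero element of this space vanishes nowhere. Hence there is no such subbundle, which means that $D_{\rho}^{\vee}$ is nef. Since $c_1(D_{\rho})=0$, the bundle $D_{\rho}$ is numerically flat.

By \cite[Theorem~1.18]{DPS}, a numerically flat bundle is a successive extension of unitary flat bundles. For a unitary local system $V$, Hodge theory shows that $\HH^1(X,V\otimes\OO_X)$ is a direct summand of $\HH^1(\Gamma,V)=0$. So the extensions split, and $D_{\rho}$ is the bundle attached to a unitary representation $u(\rho)$ of dimension $n$. By Lemma~\ref{lem:const} and Theorem~\ref{thm:Sch}(iii) again,
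\[
\mathrm{Hom}_{\OO_X}(D_{\rho},D_{\rho'})\otimes C=\HH^0(X_C,M_{\rho}^{\vee}\otimes M_{\rho'})=\mathrm{Hom}_{\Gamma}(\rho,\rho')\otimes C.
\]
Hence the $u(\rho)$ are irreducible and pairwise non-isomorphic. Thus $u$ is an injection of the finite set $\mathcal{R}$ into itself, and so it is surjective.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Take $\Lambda$ and $\LL$ as in Construction~\ref{con:order}. By Lemma~\ref{lem:ext}, $\LL$ is de Rham. Suppose that $\lambda(\LL)=0$. By Lemma~\ref{lem:unit}, the image of $\Gamma$ in $\prod_{\rho}M_n(\CC)=\Lambda\otimes\CC$ is bounded. It lies in the discrete subgroup $\Lambda$, so it is finite. This contradicts the choice of $n$.
\end{proof}

\section{Proofs of the theorems}\label{sec:Pro}
\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Suppose that $b_2(\Gamma)=0$. By Lemma~\ref{lem:HL}, Assumption~\ref{ass} holds. Take $\Lambda$ and $\LL$ as in Proposition~\ref{prop:rigid}, for a prime $p$ at which \Gp\ holds. By Lemma~\ref{lem:van} applied to $\Lambda$, the pull-back of $\ell_2$ to $\HH^3(\Gh,\qp)$ is zero. By Proposition~\ref{prop:asph}, the non-zero class $\lambda(\LL)$ lies in the image of $\HH^2(\Gh,\qp)\to\HH^2(X,\qp)$. This map factors through $\HH^2(\Gamma,\qp)=0$, which is a contradiction.

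The last assertion follows, because a K\"ahler group which is linear over $\CC$ is the fundamental group of a smooth projective variety, by Claudon \cite[Corollary~1.3]{Cla}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Gri}]
Identify $\CC$ with $\qpbar$ and descend $f$ to a finite extension $K$ of $\qp$. Let $\LL$ be $R^kf_*\zp$ modulo torsion. By \cite[Theorem~8.8]{Sch}, it is de Rham and $\gr^aD_{\dR}(\LL)=R^{k-a}f_*\Omega^a_{Y/X}$. Hence $\lambda(\LL)=-\lambda^k(f)$. The action of $\Gamma$ preserves the lattice given by $R^kf_*\Z$. By Lemma~\ref{lem:van} and Proposition~\ref{prop:asph}, $\lambda^k(f)$ lies in $\HH^2(\Gamma,\Q)\otimes\qp$. Being rational, it lies in $\HH^2(\Gamma,\Q)$.

By \cite[\S7]{Gri}, $\lambda^k(f)$ is represented by a semipositive $(1,1)$-form whose kernel is that of the differential of the period map. So $\lambda^k(f)^j\cup\omega^{\dim X-j}>0$ for $j\le r$ and an ample class $\omega$. Thus the $j$-th power of $\lambda^k(f)$ is non-zero in $\HH^{2j}(\Gamma,\Q)$.
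\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Pro}]
First suppose that Assumption~\ref{ass} holds, and let $p$ be any prime. If $\HH^3(\Gh,\qp)=0$, then Propositions~\ref{prop:rigid} and~\ref{prop:asph} give $\HH^2(\Gh,\qp)\ne0$.

Otherwise, by Lemma~\ref{lem:HL}, there are a representation $V$ and $1$-cocycles $\alpha,\beta$ with values in $V,V^{\vee}$ such that $\alpha\cup\beta\ne0$ in $\HH^2(\Gamma,\CC)$. These data are defined over a finitely generated subring $R\subset\CC$. By Noether normalization, for all but finitely many $p$ the ring $R$ embeds in the ring of integers of a finite extension $F$ of $\qp$. Then $V$, $\alpha$ and $\beta$ extend continuously to $\Gh$. The class $\alpha\cup\beta\in\HH^2(\Gh,F)$ is non-zero, since its restriction to $\Gamma$ is non-zero.
\end{proof}

\begin{rem}
Neither summand can be omitted from Theorem~\ref{thm:Pro}. For a curve of positive genus, $\HH^3(\Gh,\qp)=0$. On the other hand, let $\Gamma$ be a neat congruence subgroup of $Sp_{2g}(\Z)$ with $g\ge3$. It is the fundamental group of a general surface section of the minimal compactification of the Siegel modular variety. Here $\HH^2(\Gh,\qp)=0$, by the congruence subgroup property and Lazard's theorem. In this example the Griffiths class comes from $\Gamma$ but not from $\Gh$. Lemma~\ref{lem:van} and Proposition~\ref{prop:asph} then show that \Gp\ fails for every $p$, in agreement with Deligne's central extensions which are not residually finite \cite{Del}.
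\end{rem}

\end{document}
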